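\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ord}{\operatorname{Ord}}
\newcommand{\gap}{\operatorname{gap}}

\title{Zariski density of crystalline representations with prescribed Hodge--Tate weights.}
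\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $p$ be odd, let $K$ be any $p$-adic field and let $\Vb$ be any mod $p$ representation of $\mathrm{Gal}(\overline K/K)$. We determine all sets $S$ of Hodge--Tate weights such that the crystalline lifts of $\Vb$ with weights in $S$ are Zariski dense in the rigid analytic deformation space. The only obstruction comes from the determinant and Sen's polynomial. We also show that crystalline deformation rings of regular weight converge to the deformation ring with fixed determinant on inertia as soon as one gap between the weights tends to infinity. In particular, every infinite set of regular weights with this determinant gives a dense subset of the spectrum of that ring. The main new ingredient is an analytic continuation theorem for distributions on $\GL_d(\cO_K)$ which annihilate many algebraic representations.
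\end{abstract}
\maketitle
\pagestyle{plain}
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction.}
\subsection{Background.}
Let $K/\Qp$ be an extension of finite degree $n$. Let $E$ be a large coefficient field, with integers $\cO$ and residue field $\mathbb F$, and let $\cP$ be the set of embeddings $K\hookrightarrow E$. Fix a continuous representation $\Vb$ of $G_K=\mathrm{Gal}(\overline K/K)$ on $\mathbb F^d$, where $d\geq 2$. We write $(R,\fm)$ for its framed deformation ring and $\cX$ for the rigid generic fibre of $R$.

The crystalline points of regular weight are Zariski dense in $\cX$. Under various hypotheses on $\Vb$, this was proved by Colmez and Kisin for $d=2$ and $K=\Qp$ (\cite{Co08}, \cite{Ki10}), by Chenevier for $K=\Qp$ (\cite{Ch13}), and by Nakamura for general $K$ (\cite{Na10}, \cite{Na14}). B\"ockle, Iyengar and Pa\v sk\=unas \cite{BIP23b} removed all hypotheses. These proofs use the infinite fern, which requires a large supply of new weights near every weight that it meets. For the coarser Zariski topology of $\mathrm{Spec}\,R$ there are also density theorems in which the weight is fixed and the inertial type varies (\cite{HS16}, \cite{EP20}, \cite{BIP23a}). In this article we keep to crystalline representations, and determine exactly which weights are needed.

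By a \emph{weight} we mean a tuple of integers $\bk=(k_{1,\sigma}\geq\dots\geq k_{d,\sigma})_{\sigma\in\cP}$. It is \emph{regular} if the inequalities are strict. Let $\cW$ be the rigid space of characters of $\cO_K^\times$, and let $\bA$ be the rigid analytic affine space of dimension $(d-1)n$. We put
$$w_{\bk}:=\prod_{\sigma\in\cP}\sigma^{k_{1,\sigma}+\dots+k_{d,\sigma}}\in\cW,\qquad
\nu(\bk):=(k_{i,\sigma}-k_{i+1,\sigma})_{i<d,\ \sigma\in\cP}\in\bA,$$
and we let $\gap(\bk)$ be the \emph{largest} of the gaps $k_{i,\sigma}-k_{i+1,\sigma}$. Let $\Lambda$ be the universal deformation ring of $\det\Vb|_{\cO_K^\times}$, with generic fibre $\cW_{\Vb}\subseteq\cW$. A crystalline lift of weight $\bk$ can exist only if $w_{\bk}\in\cW_{\Vb}$, in which case we call $\bk$ \emph{compatible}. For a set $S$ of weights, let $\cX_S\subseteq\cX$ be the set of crystalline points whose weight lies in $S$. For an algebraic character $w\in\cW_{\Vb}$, put $R^w:=R\otimes_{\Lambda,w}\cO$, with generic fibre $\cX^w$.

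Our main theorem is the following.

\begin{thm}\label{A}
Let $p>2$, and let $S$ be any set of compatible weights.
\begin{itemize}
\item[(1)] $\cX_S$ is Zariski dense in $\cX$ if and only if $\{(w_{\bk},\nu(\bk))\mid \bk\in S\}$ is Zariski dense in $\cW_{\Vb}\times\bA$.
\item[(2)] Suppose that $w_{\bk}=w$ for all $\bk\in S$. Then $\cX_S$ is Zariski dense in $\cX^w$ if and only if $\nu(S)$ is Zariski dense in $\bA$.
\end{itemize}
\end{thm}

Taking all compatible regular weights for $S$ gives the theorems of \cite{Na14} and \cite{BIP23b} for odd $p$. The obstruction in Theorem \ref{A} comes from Sen's polynomial, whose coefficients are unbounded functions on $\cX$. Our second theorem shows that the ring $R$ does not see it. Let $R^{\bk}$ be the crystalline deformation ring of weight $\bk$, a quotient of $R^{w_{\bk}}$.

\begin{thm}\label{B}
Let $p>2$. For every $N\geq1$ there is a constant $c$ such that
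$$R^{w_{\bk}}/\fm^N\longrightarrow R^{\bk}/\fm^N$$
is an isomorphism for every compatible regular weight $\bk$ with $\gap(\bk)\geq c$.
\end{thm}

Only one gap, at one embedding, has to be large. The case $N=1$ says that $\Vb$ has crystalline lifts of all compatible regular weights, with finitely many exceptions up to twist.

\begin{corollary}\label{C}
Let $p>2$, and let $S$ be a set of compatible regular weights.
\begin{itemize}
\item[(1)] $\cX_S$ is dense in $\mathrm{Spec}\,R$ if and only if $\{w_{\bk}\mid\bk\in S,\ \gap(\bk)\geq c\}$ is dense in $\mathrm{Spec}\,\Lambda$ for every $c$.
\item[(2)] Suppose that $w_{\bk}=w$ for all $\bk\in S$. Then $\cX_S$ is dense in $\mathrm{Spec}\,R^w$ if and only if $S$ is infinite.
\end{itemize}
\end{corollary}

For $d=2$ and $K=\Qp$, a related density theorem for the special fibres of the rings $R^{\bk}$ is due to Bao \cite[\S4.2]{Ba26}. If $\mathrm{End}_{G_K}(\Vb)=\mathbb F$, all three statements pass to the universal deformation ring, over which $R$ is a power series ring.

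For example, let $K=\Qp$, $d=3$ and $w=1$, with $\det\Vb$ unramified. Any infinite set of weights $(m,0,-m)$ gives a set of points which is dense in $\mathrm{Spec}\,R^w$ but not in $\cX^w$. Next consider the weights with $\nu(\bk)=(3m,3(1+p)^m)$, $m\geq1$. They lie on a curve in the closed unit polydisc, and yet they give a dense subset of $\cX^w$. Indeed, an entire function $F$ vanishing at these pairs vanishes at $(3\log y/\log(1+p),3y)$ whenever $|y-1|<1$. Hence $F(3m,\cdot)$ has infinitely many zeros in the unit disc for each $m$, so $F=0$.

Two cases are left open. We do not prove the theorems for $p=2$; the only missing step is Theorem \ref{exist}. We also do not treat irregular weights in Theorem \ref{B} and Corollary \ref{C}.

\subsection{Overview}
In \S2 we collect the facts on deformation rings and trianguline representations that we use.

In \S3 we prove two results on the irreducible algebraic representations $V_\lambda$ of $\GL_d(\cO_K)$. Proposition \ref{limit} says that their annihilators in the Iwasawa algebra with fixed central character tend to zero. It is in the spirit of the faithfulness theorems of Ardakov--Wadsley and Mann (\cite{AW14}, \cite{Ma22}), but its proof is elementary. Theorem \ref{cont} treats locally analytic distributions. We continue the vanishing of a matrix coefficient along the Zariski closure of the weights in a character space. Far out in that space, the contributions of different cosets of an open subgroup become linearly independent, so each of them vanishes. This gives equations which are defined on the whole of $\bA$.

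In \S4 we connect functions on $\cX$ with distributions, by means of the patched representations of \cite{CEG16}. The idea of deducing density from the density of matrix coefficients is the ``capture'' method of \cite{CDP14} and \cite{EP20}. The use of the infinite fern to show that patched modules have large support also comes from \cite{EP20}; see \cite{HMS22} and \cite{BIP23a} as well. Patching requires $p\nmid 2d$. When $p\mid d$, we patch in dimension $d+1$ and take ordinary parts, using techniques similar to those of \cite{BD20}.

In \S5 we deduce the results stated above.

\subsection*{Notation.}
Let $\pi_K$ and $\varpi$ be uniformizers of $K$ and $E$, and let $q$ be the order of the residue field of $K$. Our statements are insensitive to finite extensions of $E$, which we make freely. Characters of $G_K$ are viewed as characters of $K^\times$, with uniformizers corresponding to geometric Frobenius elements. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $1$ and reduction $\omega$. We write $\mathcal T$ for the space of characters of $K^\times$, and $\mathrm{unr}(\alpha)$ for the unramified character sending $\pi_K$ to $\alpha$. The \emph{Frobenius eigenvalues} of a crystalline $V$ are those of $\varphi_K:=\varphi^{\log_pq}$ on $(\mathbf B_{\mathrm{cris}}\otimes V)^{G_K}$. A weight $\bk$ is also regarded as the point $(\prod_\sigma\sigma^{k_{i,\sigma}})_i$ of $\cW^d$. A subset of a rigid space is Zariski dense if no proper closed analytic subset contains it.

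We put $\Gamma:=\GL_d(\cO_K)$, with centre $Z=\cO_K^\times$ and congruence subgroups $\Gamma_m:=1+p^mM_d(\cO_K)$. The group $\Gamma$ acts on the continuous functions $C(\Gamma,E)$ by right translation, and $D(\Gamma,E)$ is the algebra of locally $\Qp$-analytic distributions.

\section{Review of deformation spaces and trianguline representations}

\subsection{review of deformation rings}

\begin{prop}\label{rings}
\begin{itemize}
\item[(1)] $R$ is reduced, flat over $\Lambda$, and equidimensional of dimension $1+d^2+nd^2$.
\item[(2)] For algebraic $w\in\cW_{\Vb}$, the ring $R^w$ is an $\cO$-flat normal domain, and $\cX^w$ is irreducible. The union of these $\cX^w$ is Zariski dense in $\cX$.
\item[(3)] For regular $\bk$, the crystalline lifts of weight $\bk$ are the points of the generic fibre $\cX^{\bk}$ of a reduced $\cO$-flat quotient $R^{\bk}$ of $R$, possibly zero. The space $\cX^{\bk}$ is smooth of dimension $d^2+nd(d-1)/2$. The characteristic polynomial of $\varphi_K$ is given by an element $P_{\bk}(X)\in R^{\bk}[1/p][X]$.
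\end{itemize}
\end{prop}
\begin{proof}
For (1) see \cite[Theorems 1.1, 1.2, Corollary 1.3]{BIP23a}. For (3) see \cite[Theorem 2.5.5, Corollary 2.7.7, Theorem 3.3.8]{Ki08}.

By \cite[Theorems 1.2, 1.5]{BIP23a}, $R^w$ is flat over the ring $\cO[[t]]$ which parametrizes the determinant, and $R^w/t$ is a normal domain. Hence $R^w$ is a normal domain, and $\cX^w$ is irreducible by \cite[Theorem 2.3.1]{Con99}. Let $\cW^0$ be the identity component of $\cW$, and extend its points to $K^\times$ by sending $\pi_K$ to $1$. Each component of $\cW_{\Vb}$ contains an algebraic character, and the $d$-th power map of $\cW^0$ is surjective. So each point of $\cX$ is a twist of a point of some $\cX^w$ by a point of $\cW^0$. Algebraic characters are Zariski dense in $\cW^0$, and (2) follows.
\end{proof}

\subsection{review of trianguline deformations}
A point $\delta\in\mathcal T^d$ is \emph{regular} if no $\delta_i/\delta_j$ with $i\neq j$ has the form $\prod\sigma^{-m_\sigma}$ or $\varepsilon\prod\sigma^{m_\sigma}$ with all $m_\sigma\geq0$. Let $\cU\subseteq\cX\times\mathcal T^d$ be the set of pairs $(x,\delta)$ such that $\delta$ is regular and is the parameter of a triangulation of the representation $V_x$.

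Let $V$ be crystalline of regular weight $\bk$, and suppose that its Frobenius eigenvalues satisfy $\alpha_i/\alpha_j\notin\{1,q\}$ for $i\ne j$. Each ordering $\alpha$ of them defines a triangulation. The ordering is \emph{non-critical} if the parameter of this triangulation is
$$\delta(\bk,\alpha):=\Bigl(\mathrm{unr}(\alpha_i)\prod_\sigma\sigma^{k_{i,\sigma}}\Bigr)_{1\leq i\leq d},$$
which is a regular point of $\mathcal T^d$. One calls $V$ \emph{benign} if all orderings are non-critical.

\begin{prop}\label{tri}
Let $\bk$ be regular.
\begin{itemize}
\item[(1)] Every non-empty admissible open subset of $\cX^{\bk}$ contains a benign point.
\item[(2)] $\cU$ is Zariski locally closed, and with its reduced structure it is smooth over $\cW^d$. Its fibre over $\bk$ maps into $\cX^{\bk}$.
\item[(3)] Let $x\in\cX^{\bk}$ be benign. The image $t_\alpha\subseteq T_x\cX$ of the tangent space of $\cU$ at $(x,\delta(\bk,\alpha))$ consists of the first order deformations to which the triangulation lifts. Moreover $\sum_\alpha t_\alpha=T_x\cX$.
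\end{itemize}
\end{prop}
\begin{proof}
Part (1) is \cite[Lemma 4.2]{Na14}. For the structure of $\cU$ see \cite[Th\'eor\`eme 2.6]{BHS17} and its proof; compare \cite[\S3]{Na14}. The assertion on the fibre is \cite[Lemma 3.14]{Na14}. The last equality is \cite[Theorem 3.19]{Ch11} and \cite[Theorem 2.61]{Na10}.
\end{proof}

\section{Annihilators of algebraic representations}

This section contains the main new arguments. It holds for every $p$.

\subsection{matrix coefficients}
For a dominant weight $\lambda=(\lambda_{i,\sigma})$, let $V_\lambda$ be the irreducible algebraic representation of $\GL_d^{\cP}$ with highest weight $\lambda$. We restrict it to $\GL_d(K)$ through $g\mapsto(\sigma(g))_\sigma$. Let $\zeta_\lambda\in\cW$ be its central character on $Z$. Put $\cI:=\{1,\dots,d-1\}\times\cP$, so that $\nu(\lambda)=(\nu_\iota(\lambda))_{\iota\in\cI}$.

Let $u=(a,b)$ with $a,b\in\GL_d(\cO)^{\cP}$. For $g\in\Gamma$ and $\iota=(i,\sigma)$, let $\Delta_\iota(u,g)$ be the upper left $i\times i$ minor of $a_\sigma\sigma(g)b_\sigma$. Put
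$$f_\lambda(u,g):=\prod_{\iota\in\cI}\Delta_\iota(u,g)^{\nu_\iota(\lambda)}\prod_{\sigma\in\cP}\sigma(\det g)^{\lambda_{d,\sigma}}.$$
Up to a non-zero factor independent of $g$, this is $\langle v^*,agbv\rangle$, where $v$ is a highest weight vector of $V_\lambda$ and $v^*$ is a lowest weight vector of the dual. So if a distribution $\mu$ kills $V_\lambda$, then $\int f_\lambda(u,g)\,d\mu(g)=0$ for all $u$. Conversely, by irreducibility, vanishing for a set of $u$ which is Zariski dense in $(\GL_d^{\cP})^2$ implies that $\mu$ kills $V_\lambda$.

Call $u$ \emph{good} if $\Delta_\iota(u,g)\in\cO^\times$ for all $\iota$ and $g$. Given $b$, this asks that the reduction of $a$ avoid finitely many hypersurfaces. So after enlarging $E$, every $b$ belongs to a good pair. Put $T_0:=(\cO^\times)^{\cI}$ and $T:=T_0\times\cO_K^\times$. For good $u$, let
$$t(u,g):=\bigl((\Delta_\iota(u,g))_\iota,\det g\bigr)\in T.$$
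Then $f_\lambda(u,g)=\chi_\lambda(t(u,g))$ for the evident character $\chi_\lambda:T\to\cO^\times$.

\subsection{limits of annihilators}

\begin{prop}\label{limit}
Let $\lambda_1,\lambda_2,\dots$ be dominant weights with the same central character $\zeta$ and with $\gap(\lambda_s)\to\infty$. Let $\mu_s\in\cO[[\Gamma]]$ kill $V_{\lambda_s}$, and suppose that $\mu_s\to\mu$ in the profinite topology. Then $\int F\,d\mu=0$ for every $F\in C(\Gamma,E)$ with central character $\zeta$.
\end{prop}
\begin{proof}
Passing to a subsequence, we fix $\iota=(j,\sigma)$ with $\nu_\iota(\lambda_s)\to\infty$.

After enlarging $E$, there is a $j$-plane $x\subseteq E^d$ whose stabilizer in $\sigma(\GL_d(K))$ is the centre. To see this, take the graph of a $(d-j)\times j$ matrix $X$ such that the monomials of degree $\leq 2$ in its entries are linearly independent over $\sigma(K)$. Suitable powers of an element of large degree will do as entries. A block matrix $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ fixes $x$ if and only if $C+DX=X(A+BX)$. If the matrix is defined over $\sigma(K)$, this equation then holds for all $X$, so the matrix is scalar.

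Choose a good $u=(a,b)$ such that the first $j$ columns of $b_\sigma$ span $x$. For each set $J$ of $j$ rows, let $\phi_J(g)$ be the minor of $a_\sigma\sigma(g)b_\sigma$ on the rows $J$ and the first $j$ columns, divided by $\Delta_\iota(u,g)$. These are the Pl\"ucker coordinates of $a_\sigma\sigma(g)x$, so they separate the points of $\Gamma/Z$. By the Stone--Weierstrass theorem of Kaplansky \cite{Ka50}, the polynomials in the $\phi_J$ are dense in $C(\Gamma/Z,E)$.

Let $Q$ be such a polynomial. If $\nu_\iota(\lambda_s)\geq\deg Q$, then $f_{\lambda_s}(u,g)Q(g)$ is the value at $agb$ of a regular function on $\GL_d^{\cP}$ which transforms by $\lambda_s$ under right translation by upper triangular matrices. It is therefore a matrix coefficient of $V_{\lambda_s}$, and its integral against $\mu_s$ is zero.

The group $\Hom_{\mathrm{cont}}(T,\cO^\times)$ is compact for uniform convergence. So along a subsequence, $f_{\lambda_s}(u,\cdot)$ converges uniformly to a function $f_\infty:\Gamma\to\cO^\times$ with central character $\zeta$. We obtain $\int f_\infty Q\,d\mu=0$ for all $Q$. This proves the proposition, since $F/f_\infty\in C(\Gamma/Z,E)$.
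\end{proof}

\subsection{analytic continuation}

\begin{thm}\label{cont}
Let $\mu\in D(\Gamma,E)$ kill $V_\lambda$ for all $\lambda$ in a set $S$. Let $\zeta$ be an algebraic character such that the Zariski closure of $\{(\zeta_\lambda,\nu(\lambda))\mid\lambda\in S\}$ in $\cW\times\bA$ contains $\{\zeta\}\times\bA$. Then $\mu$ kills every $V_\lambda$ with $\zeta_\lambda=\zeta$.
\end{thm}

Fix a good pair, and let $\mathbb B$ be the closed polydisc of pairs congruent to it modulo $p$. Every point of $\mathbb B(E)$ is good. We identify $\mathbb B$ with a unit polydisc, and give $\cO(\mathbb B)$ and the $1$-forms on $\mathbb B$ the Gauss norm. Each $\Delta_\iota(\cdot,g)$ is a unit of $\cO(\mathbb B)$. For $\nu\in\overline E{}^{\cI}$, put $|\nu|:=\max_\iota|\nu_\iota|_p$ and
$$\eta(\nu,g):=\sum_{\iota\in\cI}\nu_\iota\, d\log\Delta_\iota(\cdot,g).$$

\begin{lemma}\label{estimate}
Let $H\subseteq\Gamma$ be an open subgroup containing $Z$. There is $c_H>0$ such that $\|\eta(\nu,g)-\eta(\nu,g')\|\geq c_H|\nu|$ for all $\nu$ and all $g,g'$ with $gH\neq g'H$.
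\end{lemma}
\begin{proof}
The set of these pairs $(g,g')$ is compact, and the forms depend continuously on them. So it is enough to show that the forms $d\log(\Delta_\iota(\cdot,g)/\Delta_\iota(\cdot,g'))$ are linearly independent when $g^{-1}g'\notin Z$. Different $\sigma$ involve different variables. We may thus fix $\sigma$, drop it from the notation, and regard the forms as rational forms on $\GL_d^2$.

The change of variables $(a,b)\mapsto(agb,b)$ shows that $\Delta_i(\cdot,g)$ cuts out a prime divisor for $1\leq i\leq d-1$. Taking residues, it suffices to show that the $2(d-1)$ divisors attached to $g$ and $g'$ are distinct. Suppose that $\Delta_i(\cdot,h)$ and $\Delta_j(\cdot,h')$ have the same divisor. Their ratio is a unit $c\det(a)^r\det(b)^s$. Both polynomials have degree less than $d$ in $a$ and in $b$. Hence $r=s=0$, and $i=j$. It follows that $\wedge^ih=c\wedge^ih'$. So $h^{-1}h'$ fixes every $i$-plane and is scalar.
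\end{proof}

Let $\widehat T=\widehat T_0\times\cW$ be the rigid space of continuous characters of $T$. Let $\mathcal V\subseteq\widehat T_0$ be the closed subspace of characters with $E$-linear derivative. Such a character equals $t\mapsto\exp(\sum\nu_\iota\log t_\iota)$ near $1$, and this defines a morphism $\nu:\mathcal V\to\bA$. For $\chi\in\mathcal V\times\cW$, define $\zeta(\chi)\in\cW$ by $z\mapsto\chi((\sigma(z)^i)_{i,\sigma},z^d)$. The morphism
$$\rho:\mathcal V\times\cW\to\cW\times\bA,\qquad\chi\mapsto(\zeta(\chi),\nu(\chi))$$
sends $\chi_\lambda$ to $(\zeta_\lambda,\nu(\lambda))$. For $\Omega\subseteq\Gamma$ compact open and $u\in\mathbb B(E)$, put
$$\Phi_\Omega(u,\chi):=\int_\Omega\chi(t(u,g))\,d\mu(g).$$
This is the Fourier transform of a distribution on $T$, so it is analytic in $\chi\in\widehat T$.

\begin{lemma}\label{separate}
Let $Y\subseteq\mathcal V\times\cW$ be an irreducible closed analytic subset on which $|\nu|$ is unbounded. Suppose that $\Phi_\Gamma(u,\cdot)$ vanishes on $Y$ for all $u\in\mathbb B(E)$. Then so does $\Phi_{gH}(u,\cdot)$, for all $u\in\mathbb B(E)$, all $g\in\Gamma$ and all open subgroups $H\supseteq Z$.
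\end{lemma}
\begin{proof}
The locus $c_H|\nu|>1$ is a non-empty admissible open subset of $Y$. It is Zariski dense in $Y$ by \cite[Lemma 2.2.3]{Con99}. So it suffices to treat a point $\chi$ of this locus, defined over a finite extension $E'$.

Choose $m$ large with $\Gamma_m\subseteq H$, and let $g_1,\dots,g_r$ represent $\Gamma/\Gamma_m$. Put $e_j(u):=\chi(t(u,g_j))$. For $h\in\Gamma_m$ we have $\Delta_\iota(\cdot,g_jh)/\Delta_\iota(\cdot,g_j)\equiv1\pmod{p^m}$. So for $m$ large, $\chi(t(u,g_jh))/e_j(u)$ is given on $\mathbb B(E)\times\Gamma_m$ by a single convergent power series in $u$ and in $\mathbb Z_p$-coordinates of $h$. Integrating over $h$, we get
$$\Phi_{g_j\Gamma_m}(u,\chi)=A_j(u)e_j(u)\quad\text{with }A_j\in\cO(\mathbb B_{E'}),\qquad\text{and}\qquad\sum_jA_je_j=0 .$$

Fix $u_0\in\mathbb B(E)$. Near $u_0$, the function $e_j$ is given by a power series with $d\log e_j=\eta(\nu(\chi),g_j)$. Thus the last relation holds in the fraction field of $E'[[u-u_0]]$. This field contains $\mathcal F:=\mathrm{Frac}\,\cO(\mathbb B_{E'})$, and each line $\mathcal Fe_j$ in it is a simple differential module over $\mathcal F$. If $\psi:\mathcal Fe_j\to\mathcal Fe_l$ is an isomorphism of differential modules, then $\psi(e_j)/e_j$ has zero differential. It is then a constant, so the two lines are equal. Hence the sum of the distinct lines is direct, and the terms $A_je_j$ in each line add up to zero.

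Suppose that $\mathcal Fe_j=\mathcal Fe_l$. The logarithmic differential of an element of $\mathcal F^\times$ has Gauss norm at most $1$. Applying this to $e_j/e_l$ and using Lemma \ref{estimate}, we find $g_jH=g_lH$. Therefore $\sum_{g_j\in gH}A_je_j=0$, and evaluation at $u_0$ gives $\Phi_{gH}(u_0,\chi)=0$.
\end{proof}

\begin{lemma}\label{bounded}
Let $Y\subseteq\mathcal V\times\cW$ be an irreducible closed analytic subset on which $|\nu|$ is bounded. Then $\rho(Y)$ is a closed analytic subset of $\cW\times\bA$.
\end{lemma}
\begin{proof}
Let $B\subseteq\bA$ be any closed ball containing $\nu(Y)$. There is an open subgroup $T_1\subseteq T_0$ on which $\exp(\sum\nu_\iota\log t_\iota)$ converges for all $\nu\in B$. The quotient of $\chi|_{T_1}$ by this exponential has finite order, so it is locally constant on $\nu^{-1}(B)$. As $\widehat T_0\to\widehat T_1$ is finite, $\nu^{-1}(B)$ is a disjoint union of spaces finite over $B$. Since $Y$ is connected, it lies in $\mathcal V_1\times\cW$ for one such space $\mathcal V_1$. The $d$-th power map of $\cW$ is finite, so $\rho:\mathcal V_1\times\cW\to\cW\times B$ is finite. Thus $\rho(Y)$ is closed analytic in $\cW\times B$ for all large $B$.
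\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}]
We first attach to $\mu$ a closed analytic subset $\cZ_\mu$ of $\cW\times\bA$. Let $\Gamma_m^1:=\Gamma_m\cap\mathrm{SL}_d(\cO_K)$. We only consider $m\geq2$ so large that $Z\cap\Gamma^1_m=1$. Then $H_m:=Z\times\Gamma_m^1$ is open in $\Gamma$. Let $B_m\subseteq\bA$ be the ball $|\nu|\leq p^{m-2}$. For $g\in\Gamma$, $h\in\Gamma_m^1$, $u\in\mathbb B(E)$ and $\nu\in B_m$, put
$$e(u,g,h;\nu):=\exp\Bigl(\sum_\iota\nu_\iota\log\frac{\Delta_\iota(u,gh)}{\Delta_\iota(u,g)}\Bigr).$$
We obtain analytic functions on $\cW\times B_m$ by setting
$$\Psi_{m,g,u}(\xi,\nu):=\int_{(z,h)\in Z\times\Gamma_m^1}\xi(z)\,e(u,g,h;\nu)\,d\mu(gzh).$$
They satisfy
\begin{align}
\Psi_{m,g,u}(\xi,\nu)&=\sum_{h\in\Gamma^1_m/\Gamma^1_{m+1}}e(u,g,h;\nu)\,\Psi_{m+1,gh,u}(\xi,\nu),\label{eq1}\\
\Phi_{gH_m}(u,\chi_\lambda)&=f_\lambda(u,g)\,\Psi_{m,g,u}(\zeta_\lambda,\nu(\lambda)).\label{eq2}
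\end{align}
Let $\cZ_m\subseteq\cW\times B_m$ be the common zero locus of all $\Psi_{m',g,u}$ with $m'\geq m$. By \eqref{eq1} we have $\cZ_{m+1}\cap(\cW\times B_m)=\cZ_m$. So $\cZ_\mu:=\bigcup_m\cZ_m$ is closed analytic in $\cW\times\bA$. If $\rho(\chi_\lambda)\in\cZ_\mu$, then summing \eqref{eq2} over $\Gamma/H_m$ gives $\int f_\lambda(u,g)\,d\mu(g)=0$ for all $u\in\mathbb B(E)$, so $\mu$ kills $V_\lambda$. It remains to prove that $\{\zeta\}\times\bA\subseteq\cZ_\mu$.

The points $\chi_\lambda$ with $\lambda\in S$ lie in one affinoid of $\widehat T$. So their Zariski closure in $\mathcal V\times\cW$ has finitely many irreducible components $Y$, and $\Phi_\Gamma(u,\cdot)$ vanishes on each of them. If $|\nu|$ is unbounded on $Y$ and $\chi_\lambda\in Y$, then $\rho(\chi_\lambda)\in\cZ_\mu$ by Lemma \ref{separate} and \eqref{eq2}. By Lemma \ref{bounded}, the images of the other components form a closed analytic set $\cZ'$ on which $|\nu|$ is bounded. The hypothesis now gives $\{\zeta\}\times\bA\subseteq\cZ_\mu\cup\cZ'$. Since $\{\zeta\}\times\bA$ is irreducible and is not contained in $\cZ'$, it lies in $\cZ_\mu$.
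\end{proof}

\section{Construction of arithmetic Banach representations}

\subsection{definitions}
For a regular weight $\bk$, put $V_{\bk}:=V_\lambda$, where $\lambda_{i,\sigma}=k_{i,\sigma}+i-1$. The pairs $(w_{\bk},\nu(\bk))$ and $(\zeta_\lambda,\nu(\lambda))$ differ by a fixed translation of $\cW\times\bA$. For a representation $\Pi$ of $\GL_d(K)$, put
$$\Pi(\bk):=\Hom_\Gamma(V_{\bk},\Pi)=(V_{\bk}^\vee\otimes\Pi)^\Gamma.$$
Let $\mathsf T_i$ be the operator on this space given by the double coset of the diagonal matrix with $i$ entries $\pi_K$ and $d-i$ entries $1$. Put $\mathsf H_d(X):=\sum_{i=0}^d(-1)^iq^{i(i-1)/2}\mathsf T_iX^{d-i}$.

\begin{defn}
An \emph{arithmetic representation} for $\Vb$ is a unitary Banach representation $\Pi$ of $\GL_d(K)$ over a finite extension $E'$ of $E$, with a commuting action of $R$ on its unit ball $\Pi^\circ$, satisfying the following conditions.
\begin{itemize}
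\item[(A1)] $\Pi^\circ|_\Gamma$ is a direct summand of $C(\Gamma,\cO_{E'})^r$ for some $r$, and each vector of $\Pi^\circ/\varpi$ is killed by a power of $\fm$.
\item[(A2)] For each regular $\bk$, the ring $R$ acts on $\Pi(\bk)$ through $R^{\bk}$, and $\mathsf H_d(X)=P_{\bk}(X)$ on $\Pi(\bk)$.
\end{itemize}
By (A1), each $\Pi(\bk)$ is finite dimensional. The \emph{support} of a family of arithmetic representations is the union $\Sigma\subseteq\cX$ of the supports of all the modules $\Pi(\bk)$, for $\Pi$ in the family. The family is \emph{complete} if $\Sigma\neq\emptyset$ and each $\Sigma\cap\cX^{\bk}$ is a union of connected components of $\cX^{\bk}$.
\end{defn}

\begin{lemma}\label{matrix}
Let $\Pi$ be arithmetic. To each $f\in\cO(\cX)$ one can attach a matrix $\mu(f)\in M_r(D(\Gamma,E'))$ such that, for every regular $\bk$, the function $f$ kills $\Pi(\bk)$ if and only if the entries of $\mu(f)$ kill $V_{\bk}$. On $R$, the map $\mu$ is a continuous map to $M_r(\cO_{E'}[[\Gamma]])$.
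\end{lemma}
\begin{proof}
Extend the action of $f\in R$ by zero on a complement of $\Pi^\circ$ in $C(\Gamma,\cO_{E'})^r$. An equivariant endomorphism of this module is left convolution by a matrix $\mu(f)$ of measures. It acts on $\Hom_\Gamma(V_{\bk},C(\Gamma,E')^r)=(V_{\bk}^\vee)^r$ through the transposes of the actions of its entries on $V_{\bk}$. This proves the lemma for $f\in R$; continuity follows from (A1).

Write $R$ as a quotient of $\cO[[X_1,\dots,X_s]]$. Any $f\in\cO(\cX)$ lifts to a power series converging on the open unit polydisc. Let $H$ be an open normal uniform subgroup of $\Gamma$, and let $\mathfrak n\subseteq\cO_{E'}[[\Gamma]]$ be the open ideal generated by the maximal ideal of $\cO_{E'}[[H]]$. The topology of $D(\Gamma,E')$ is defined by submultiplicative norms which are $\leq1$ on $\cO_{E'}[[\Gamma]]$ and $<1$ on $\mathfrak n$ (\cite[\S\S4, 5]{ST03}). A power of each $\mu(X_i)$ lies in $M_r(\mathfrak n)$. So applying $\mu$ term by term to our power series gives a convergent series. Its sum has the required property, by continuity of the action on $V_{\bk}$.
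\end{proof}

\subsection{existence of complete families}

\begin{prop}\label{patch}
Suppose that $p\nmid2d$. Let $x\in\cX$ be crystalline of regular weight and potentially diagonalizable. Then there is a complete family whose support contains $x$.
\end{prop}
\begin{proof}
We recall what is proved in \cite{CEG16}. There are a power series ring $S_\infty$ over $\cO$, a complete local $S_\infty$-algebra $R_\infty=R\widehat\otimes_\cO A$ with $A$ flat over $\cO$, and a compact $R_\infty[\GL_d(K)]$-module $M_\infty$ which is finite projective over $S_\infty[[\Gamma]]$ (\S2 there). Put $M_\infty(\bk):=V_{\bk}\otimes_{\cO[[\Gamma]]}M_\infty$. The ring $R$ acts on it through $R^{\bk}$, we have $\mathsf H_d=P_{\bk}$ on it, and its support is a union of irreducible components of $\mathrm{Spec}(R^{\bk}\widehat\otimes A)[1/p]$ (Lemmas 4.17, 4.18 and Theorem 4.19 there). The image of this support in $\cX^{\bk}$ is thus a union of connected components. The global data can be chosen so that it contains $x$, when $\bk$ is the weight of $x$ (proof of Corollary 5.4 there).

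For each point $s:S_\infty\to\cO_{E'}$, let $\Pi_s$ be the continuous $E'$-dual of $M_\infty\otimes_{S_\infty,s}\cO_{E'}$. Then $\Pi_s(\bk)$ is dual to the fibre of $M_\infty(\bk)$ at $s$. So the $\Pi_s$ form the required family.
\end{proof}

\begin{thm}\label{exist}
If $p>2$, then a complete family exists for every $\Vb$.
\end{thm}
\begin{proof}
By \cite[Theorem 6.4.4]{EG23}, $\Vb$ has a potentially diagonalizable crystalline lift of regular weight. So we may assume that $p\mid d$, and then $p\nmid2(d+1)$.

Choose an unramified character $\overline\theta$ which is not a constituent of $\Vb$. We mark with a prime the objects attached to $\Vb\oplus\overline\theta$. Consider lifts of $\Vb\oplus\overline\theta$ together with a subrepresentation which lifts $\Vb$ and is a direct summand as a module. They are classified by an $R'$-algebra $R''$, which is a quotient of $R'$ because $\Hom_{G_K}(\Vb,\overline\theta)=0$. Projection to the first $d$ coordinates frames the subrepresentation, and gives a map $R\to R''$.

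Below, $\bk$ is a regular weight for $\GL_d$, and $l\in\mathbb Z^{\cP}$ is such that $\prod\sigma^{l_\sigma}$ is residually trivial on $\cO_K^\times$. We put $c_l:=\prod\sigma(\pi_K)^{l_\sigma}$. We write $l\ll\bk$ if all $l_\sigma$ are smaller than a suitable constant depending only on $\bk$. Then $(\bk,l)$ is a regular weight for $\GL_{d+1}$.

\emph{Step 1: the ordinary locus.} Let $U_{\bk,l}\subseteq\cX'^{(\bk,l)}$ be the set of points having a Frobenius eigenvalue $\beta$ such that
\begin{equation}\label{eq3}
\beta c_l\ \text{ is a unit lifting }\ \overline\theta(\pi_K).
\end{equation}
By weak admissibility, every eigenvalue $\gamma$ satisfies $|\gamma c_l|\geq1$, with equality for at most one of them. So $U_{\bk,l}$ is the admissible open set where $c_l^{-1}\mathrm{tr}\,\varphi_K^{-1}$ lifts $\overline\theta(\pi_K)^{-1}$. At $y\in U_{\bk,l}$, the rank one quotient of the filtered $\varphi$-module with eigenvalue $\beta$ is weakly admissible of weight $l$. Hence $V_y$ is an extension of a crystalline lift $\theta$ of $\overline\theta$ by a crystalline lift of $\Vb$ of weight $\bk$.

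As $U_{\bk,l}$ is reduced, it follows that $\ker(R'\to R'')$ vanishes on it, and that $R\to R''$ induces a morphism $\mathrm{pr}:U_{\bk,l}\to\cX^{\bk}$. On $U_{\bk,l}$ we have $P_{(\bk,l)}(X)=\mathrm{pr}^*P_{\bk}(X)\cdot(X-\beta)$, and the two factors are coprime.

\emph{Step 2: ordinary parts.} Let $\Pi'$ be an arithmetic representation for $\Vb\oplus\overline\theta$. Let $P=LN$ be the upper parabolic subgroup of $\GL_{d+1}(K)$ with $L=\GL_d(K)\times K^\times$. Let $P_0,L_0,N_0$ be the groups of integral points, and put $z:=\mathrm{diag}(\pi_K,\dots,\pi_K,1)$. An element $h\in L$ with $hN_0h^{-1}\subseteq N_0$ acts on $N_0$-invariants by $v\mapsto\sum_{y\in N_0/hN_0h^{-1}}yhv$.

By (A1), $(\Pi'^\circ/\varpi^m)^{N_0}$ is an injective smooth representation of $L_0$ over $\cO_{E'}/\varpi^m$. It is a union of finite $z$-stable modules. So its ordinary part, on which $z$ is bijective, is a direct summand and is again injective. The limit over $m$ of the ordinary parts is the unit ball of an admissible unitary representation $\Ord\Pi'$ of $L$ (\cite[\S\S3.3, 3.4]{Em10}). By injectivity, this unit ball is a direct summand of some $C(L_0,\cO_{E'})^r$.

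Let $\Pi''$ be the direct summand of $\Ord\Pi'$ on whose reduction the factor $K^\times$ acts with generalized eigencharacter $\overline\theta\omega^d$. Let $\Pi_l\subseteq\Pi''$ be the eigenspace of $\cO_K^\times$ for $\chi_l:=\prod\sigma^{l_\sigma+d}$. This is a representation of $\GL_d(K)$ satisfying (A1), with $R'$ in place of $R$.

\emph{Step 3: control.} We claim that for $l\ll\bk$, the $R'$-module $\Pi_l(\bk)$ is isomorphic to the part of $\Pi'(\bk,l)$ supported on $U_{\bk,l}$. We claim also that, under this isomorphism, $\mathsf H_{d+1}(X)=\mathsf H_d(X)(X-\mathsf b)$ for an operator $\mathsf b$ whose eigenvalues satisfy \eqref{eq3}.

Put $V:=V_{(\bk,l)}$, so that $V^N=V_{\bk}\otimes\chi_l$. Let $\pi$ be the admissible representation formed by the smooth vectors of $V^\vee\otimes\Pi'$. Let $\mathsf b$ be $q^d$ times the action of $(1,\pi_K)\in L$ on $W:=(\pi_N\otimes\delta_P^{-1})^{L_0}$, where $\delta_P$ is the modulus character.

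We recall the usual argument of Hida theory (compare \cite[\S4]{BD20}, \cite[\S4]{He23}). Let $V^\circ$ be a stable lattice which is the sum of its weight spaces. Rescale $z^{-1}$ on $V$ so that it is the identity on $V^N$; it is then divisible by $\varpi$ on the other weight spaces. It follows that a power of the rescaled Hecke operator of $z$ kills the kernel and the cokernel of the restriction map
$$\Hom_{P_0}(V^\circ,\Pi'^\circ/\varpi^m)\longrightarrow\Hom_{L_0}\bigl(V^\circ\cap V^N,(\Pi'^\circ/\varpi^m)^{N_0}\bigr).$$
This operator also lowers the level along the opposite unipotent radical. So the ordinary part of the source is invariant under the parahoric subgroup of $P$. We pass to the limit and use Casselman's canonical lifting. This identifies $\Hom_{L_0}(V^N,\Ord\Pi')$ with the part of $W$ on which the rescaled $z$ has unit eigenvalues. The centre of $\GL_{d+1}(K)$ acts unitarily on $\Pi'$, and the action of $(1,\pi_K)$ on $\Ord\Pi'$ corresponds to $\mathsf bc_l\varepsilon(\pi_K)^d$. Hence $\Pi_l(\bk)$ is the part of $W$ on which the eigenvalues $\beta$ of $\mathsf b$ satisfy \eqref{eq3}.

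Since $\Pi_l$ is unitary, the operators $\mathsf T_i$ and $\mathsf T_d^{-1}$ on $\Pi_l(\bk)$ are bounded in terms of $\bk$. So are the valuations of the roots $\alpha_1,\dots,\alpha_d$ of $\mathsf H_d$. By Step 1, the same holds for the Frobenius eigenvalues other than $\beta$ at a point of $U_{\bk,l}$. In both cases, $l\ll\bk$ gives $\beta/\alpha_i\notin\{1,q^{\pm1}\}$.

For such a multiset $\{\alpha_1,\dots,\alpha_d,\beta\}$, let $\pi_1$ be the direct summand of $\pi$ with the corresponding unramified cuspidal support. The natural map from $\pi_1$ to the parabolic induction of the $\beta$-part of $(\pi_1)_N$ is an isomorphism. Indeed, by exactness it is enough to check this on irreducible constituents, where it follows from \cite{Ze80} and the geometric lemma. Taking $\GL_{d+1}(\cO_K)$-invariants matches the corresponding generalized eigenspaces of $\Pi'(\bk,l)$ and $W$, and the Satake transform gives $\mathsf H_{d+1}(X)=\mathsf H_d(X)(X-\mathsf b)$. Together with (A2) for $\Pi'$, this proves the claim.

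\emph{Step 4: each $\Pi_l$ is arithmetic.} Let $l\ll\bk$. By Steps 1 and 3, $R'$ acts on $\Pi_l(\bk)$ through $R''$, and $R$ acts through $R^{\bk}$. The uniqueness of coprime factorizations gives $\mathsf H_d=P_{\bk}$. The characters $\chi_l$ with $l\ll\bk$ span a dense subspace of the summand of $C(\cO_K^\times,E')$ with residual character $\omega^d$. So the $\Pi_l(\bk)$ with $l\ll\bk$ span a dense subspace of $\Hom_\Gamma(V_{\bk},\Pi'')$, and the three assertions hold on this whole space. The $V_{\bk}$-isotypic vectors, for varying $\bk$, span a dense subspace of $\Pi''$. Hence $R'$ acts on $\Pi''$ through $R''$. Thus $R$ acts on $\Pi''$, and $\Pi_l$ is arithmetic for every $l$.

\emph{Step 5: completeness.} Take a potentially diagonalizable crystalline lift of $\Vb$ of regular weight $\bk_0$, and add to it a crystalline lift of $\overline\theta$ of weight $l_0\ll\bk_0$. Proposition \ref{patch} gives a complete family for $\Vb\oplus\overline\theta$ whose support $\Sigma'$ contains this sum. Let $\Sigma$ be the support of the family of all resulting $\Pi_l$. It is not empty, by Step 3. For each $\bk$, put
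$$\Sigma^{\bk}:=\bigcup_{l\ll\bk}\mathrm{pr}(\Sigma'\cap U_{\bk,l})\subseteq\Sigma\cap\cX^{\bk}.$$
A point $y\in\Sigma'\cap U_{\bk,l}$ with image $x$ is given by matrices of the form
$$\begin{pmatrix}1&0\\v&1\end{pmatrix}\begin{pmatrix}V_x&c\\0&\theta\end{pmatrix}\begin{pmatrix}1&0\\-v&1\end{pmatrix},$$
where $v$ and $c$ reduce to zero. Scaling $v$ and $c$ by a parameter in the closed unit disc connects $y$ to $V_x\oplus\theta$ within $\cX'^{(\bk,l)}$. If $x_1$ is in the same component of $\cX^{\bk}$ as $x$, it follows that $V_{x_1}\oplus\theta\in\Sigma'\cap U_{\bk,l}$. So $\Sigma^{\bk}$ is a union of components of $\cX^{\bk}$. By the density used in Step 4, its ideal in $R$ kills $\Hom_\Gamma(V_{\bk},\Pi'')$. Hence $\Sigma\cap\cX^{\bk}=\Sigma^{\bk}$.
\end{proof}

\subsection{density of the support}

\begin{lemma}\label{family}
Let $\Pi$ be arithmetic, let $x$ be a benign point in the support of $\Pi(\bk)$, and let $\alpha$ be an ordering of its Frobenius eigenvalues. Let $U$ be a neighbourhood of $(x,\delta(\bk,\alpha))$ in $\cU$. Suppose that the weight $\bk'$ is close enough to $\bk$ in $\cW^d$ and that all its gaps are large enough. Then $U$ has a point $(x',\delta')$ over $\bk'$ with $x'$ in the support of $\Pi(\bk')$.
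\end{lemma}
\begin{proof}
Let $B$ be the upper Borel subgroup, and let $J_B$ be Emerton's Jacquet functor. Let $\mathcal E\subseteq\cX\times\mathcal T^d$ be the set of $(y,\delta)$ such that $\delta_B\cdot(\delta_i\varepsilon^{i-1})_i$ is an eigencharacter of $J_B(\Pi^{\mathrm{an}}[\fm_y])$. By (A1) and \cite[Proposition 4.2.36]{Em06} (see also \cite[\S3.3]{BHS17}), $\mathcal E$ is an eigenvariety over $\cW^d$: locally it is the set of systems of eigenvalues on a finite projective module over an affinoid open of $\cW^d$. In particular, each neighbourhood of a point of $\mathcal E$ maps onto a neighbourhood of its image in $\cW^d$.

By (A2), the smooth part of $V_{\bk}^\vee\otimes\Pi[\fm_x]$ has a spherical vector with Hecke polynomial $\prod(X-\alpha_i)$. The corresponding principal series is irreducible, so it is a subquotient. All $d!$ characters of its Jacquet module therefore occur, and $(x,\delta(\bk,\alpha))\in\mathcal E$ by \cite[\S4.3]{Em06}.

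For $\bk'$ close to $\bk$, we thus find a point $(x',\delta(\bk',\alpha'))\in\mathcal E$ in any prescribed neighbourhood of $(x,\delta(\bk,\alpha))$. We may assume that the valuations of the $\delta_i(\pi_K)$ are constant on this neighbourhood. When all gaps of $\bk'$ are large, the slope is non-critical, so the eigenvector comes from locally algebraic vectors (\cite[Theorem 4.4.5]{Em06}). Also, the valuations of the $\alpha_i'$ are then far apart, so their principal series is irreducible and spherical. Hence $x'$ is in the support of $\Pi(\bk')$. By (A2), its Frobenius eigenvalues are the $\alpha'_i$.

Finally, suppose that $\alpha'$ were critical. The Hodge number of some step of the Frobenius flag would then exceed its non-critical value by at least the smallest gap. The Newton number of that step differs from this value by a fixed amount, so weak admissibility would fail. Thus our point lies in $\cU$.
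\end{proof}

\begin{prop}\label{dense}
Let $\Sigma$ be the support of a complete family. For every algebraic $w\in\cW_{\Vb}$, the set $\Sigma\cap\cX^w$ is Zariski dense in $\cX^w$.
\end{prop}
\begin{proof}
We first show that this set is not empty. Let $\zeta$ be the central character of the $V_{\bk}$ with $w_{\bk}=w$. Choose $\Pi$ in the family and $\bk_0$ with $\Pi(\bk_0)\neq0$. The central character $\zeta_0$ of $V_{\bk_0}$ is congruent to $\zeta$. By (A1), the eigenspaces of $Z$ in $\Pi^\circ$ for $\zeta$ and $\zeta_0$ have the same reduction, so both are non-zero. Now apply Proposition \ref{limit} to the constant sequences given by the entries of the idempotent $\mu(1)$. It shows that $\Pi(\bk)\neq0$ for some $\bk$ with $w_{\bk}=w$.

Let $\cZ$ be the reduced Zariski closure of $\Sigma\cap\cX^w$. Its smooth locus meets $\Sigma$. By completeness and Proposition \ref{tri} (1), the smooth locus contains a benign point $x\in\Sigma$, say of weight $\bk$. Fix an ordering $\alpha$. By Proposition \ref{tri} (2), after enlarging $E$, the point $(x,\delta(\bk,\alpha))$ has a neighbourhood $\Omega\times\mathbb D$ in $\cU$, where $\Omega\subseteq\cW^d$ and $\mathbb D$ are polydiscs. Let $\Omega^w\subseteq\Omega$ be the locus where the product of the $d$ characters is $w$.

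Let $\bk'\in\Omega^w$ be as in Lemma \ref{family}. Then $\{\bk'\}\times\mathbb D$ maps into one component of $\cX^{\bk'}$, and its image meets $\Sigma$. By completeness it maps into $\cZ$. These $\bk'$ are Zariski dense in a neighbourhood of $\bk$ in $\Omega^w$. So a neighbourhood of our point in the smooth space $\Omega^w\times\mathbb D$ maps into $\cZ$. This gives
$$t_\alpha\cap T_x\cX^w\subseteq T_x\cZ\qquad\text{for every }\alpha.$$
The space $T_x\cX=Z^1(G_K,\mathrm{ad}\,V_x)$ is the direct sum of its scalar and trace zero parts. Each $t_\alpha$ contains the scalar part, and $T_x\cX^w$ contains the trace zero part. So Proposition \ref{tri} (3) implies $T_x\cZ=T_x\cX^w$. As $\cZ$ is smooth at $x$ and $\cX^w$ is irreducible, we conclude that $\cZ=\cX^w$.
\end{proof}

\section{Zariski density of crystalline representations with prescribed weights}

We now assume that $p>2$. By Theorem \ref{exist} we may fix a complete family, with support $\Sigma$.

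\begin{proof}[Proof of Theorem \ref{B}]
Twisting by a residually trivial crystalline character is an automorphism of $R$ and does not change $\gap(\bk)$. Up to such twists there are only finitely many $w_{\bk}$. So we may fix $w=w_{\bk}$.

Suppose that the theorem fails for some $N$. Then there are weights $\bk_s$ with $\gap(\bk_s)\to\infty$, and elements $f_s\in\ker(R\to R^{\bk_s})$ which are non-zero in $R^w/\fm^N$. By compactness we may assume that $f_s\to f$. Then $f$ is non-zero in $R^w/\fm^N$.

Let $\Pi$ belong to the family. By (A2) and Lemma \ref{matrix}, the entries of $\mu(f_s)$ kill $V_{\bk_s}$ and converge to those of $\mu(f)$. By Proposition \ref{limit}, the entries of $\mu(f)$ kill every $V_{\bk}$ with $w_{\bk}=w$. So $f$ kills the corresponding $\Pi(\bk)$, and therefore vanishes on $\Sigma\cap\cX^w$. Propositions \ref{dense} and \ref{rings} (2) give $f=0$ in $R^w$, a contradiction.
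\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $(\mathcal Y,\cX_{\mathcal Y}):=(\cW_{\Vb},\cX)$ in case (1), and $(\mathcal Y,\cX_{\mathcal Y}):=(\{w\},\cX^w)$ in case (2). We view $S$ as a subset of $\mathcal Y\times\bA$.

Suppose that $S$ is Zariski dense. The irregular weights lie on finitely many hyperplanes of $\bA$, so we may remove them from $S$. Since $\cX$ is quasi-Stein, its closed analytic subsets are cut out by global functions. Let $f\in\cO(\cX)$ vanish on $\cX_S$, and let $\Pi$ belong to the family. For $\bk\in S$, the space $\cX^{\bk}$ is reduced, so $f$ kills $\Pi(\bk)$ by (A2). Lemma \ref{matrix} and Theorem \ref{cont} then show that $f$ kills $\Pi(\bk)$ for every regular $\bk$ with $w_{\bk}\in\mathcal Y$. Thus $f$ vanishes on $\Sigma\cap\cX_{\mathcal Y}$. By Propositions \ref{dense} and \ref{rings} (2), it vanishes on $\cX_{\mathcal Y}$.

Conversely, suppose that a non-zero analytic function $F$ on $\mathcal Y\times\bA$ vanishes on $S$. Regard $\bA$ as the space of $\cP$-indexed families of $d$-tuples modulo translation, so that $\mathfrak S_d^{\cP}$ acts on it. The connected components of $\mathcal Y\times\bA$ are irreducible and stable under this group. Replacing $F$ by the product of its conjugates, we may assume that it is invariant. Evaluating $F$ on the determinant and on the roots of Sen's polynomial then gives an analytic function $f$ on $\cX_{\mathcal Y}$, which vanishes on $\cX_S$. By Theorem \ref{B} with $N=1$, every compatible regular weight with large $\gap(\bk)$ is the weight of a crystalline point. Those with $w_{\bk}\in\mathcal Y$ are Zariski dense in $\mathcal Y\times\bA$. So $f$ does not vanish everywhere, and $\cX_S$ is not Zariski dense.
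\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
In (2), only finitely many weights have a given $w_{\bk}$ and bounded $\gap(\bk)$. So an infinite $S$ gives a dense set, by Theorem \ref{B} and Krull's intersection theorem. A finite $S$ does not, because $\dim R^{\bk}<\dim R^w$.

Assume the condition in (1), and let $f\in R$ vanish on $\cX_S$. By flatness, $R$ is a product of copies of $\Lambda$ as a topological $\Lambda$-module. The ideal generated by the coordinates of $f$ is generated by finitely many of them, say $a_1,\dots,a_r$. Choose $N$ such that these $r$ coordinate maps send $\fm^N$ into the maximal ideal of $\Lambda$. Suppose that $f\neq0$. Since $\Lambda$ is reduced, there is $\bk\in S$ with $\gap(\bk)$ as large as we like and with some $a_i(w_{\bk})\neq0$. Divide the image of $f$ in $R^{w_{\bk}}$ by the largest possible power of $\varpi$. One of the $r$ coordinates of the result is a unit, so the result is not in $\fm^N$. But it maps to zero in the $\cO$-flat ring $R^{\bk}$. This contradicts Theorem \ref{B}, so $f=0$.

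Finally, suppose that the condition in (1) fails for some $c$. Then a non-zero element of $\Lambda$ vanishes at all points of $\cX_S$ with $\gap(\bk)\geq c$. By Proposition \ref{rings} (1), it does not vanish identically on some irreducible component of $\mathrm{Spec}\,R$. The other points of $\cX_S$ are twists of points of finitely many $\cX^{\bk}$. Let $\Lambda_1$ be the deformation ring of the trivial character of $\cO_K^\times$. The twisting map $R\to R^{\bk}\widehat\otimes\Lambda_1$ is finite, because the $d$-th power map on $\mathrm{Spf}\,\Lambda_1$ is finite. So these points lie in a closed set of dimension at most $1+d^2+nd(d-1)/2+n<\dim R$. Hence $\cX_S$ is not dense.
\end{proof}

\begin{thebibliography}{BIP23b}
\bibitem[AW14]{AW14} K. Ardakov, S. Wadsley, Verma modules for Iwasawa algebras are faithful, M\"unster J. Math. 7 (2014).
\bibitem[Ba26]{Ba26} C. Bao, Applications of patching the coherent cohomology of modular curves, arXiv:2604.12830.
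\bibitem[BIP23a]{BIP23a} G. B\"ockle, A. Iyengar, V. Pa\v sk\=unas, On local Galois deformation rings, Forum Math. Pi 11 (2023).
\bibitem[BIP23b]{BIP23b} G. B\"ockle, A. Iyengar, V. Pa\v sk\=unas, Zariski density of crystalline points, Proc. Natl. Acad. Sci. USA 120 (2023).
\bibitem[BD20]{BD20} C. Breuil, Y. Ding, Higher $\mathcal L$-invariants for $\GL_3(\Qp)$ and local-global compatibility, Camb. J. Math. 8 (2020).
\bibitem[BHS17]{BHS17} C. Breuil, E. Hellmann, B. Schraen, Une interpr\'etation modulaire de la vari\'et\'e trianguline, Math. Ann. 367 (2017).
\bibitem[CEG+16]{CEG16} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S. W. Shin, Patching and the $p$-adic local Langlands correspondence, Camb. J. Math. 4 (2016).
\bibitem[Ch11]{Ch11} G. Chenevier, On the infinite fern of Galois representations of unitary type, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[Ch13]{Ch13} G. Chenevier, Sur la densit\'e des repr\'esentations cristallines de $\mathrm{Gal}(\overline{\mathbb Q}_p/\Qp)$, Math. Ann. 355 (2013).
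\bibitem[Co08]{Co08} P. Colmez, Repr\'esentations triangulines de dimension 2, Ast\'erisque 319 (2008).
\bibitem[CDP14]{CDP14} P. Colmez, G. Dospinescu, V. Pa\v sk\=unas, The $p$-adic local Langlands correspondence for $\GL_2(\Qp)$, Camb. J. Math. 2 (2014).
\bibitem[Con99]{Con99} B. Conrad, Irreducible components of rigid spaces, Ann. Inst. Fourier 49 (1999).
\bibitem[Em06]{Em06} M. Emerton, Jacquet modules of locally analytic representations of $p$-adic reductive groups I, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).
\bibitem[Em10]{Em10} M. Emerton, Ordinary parts of admissible representations of $p$-adic reductive groups I, Ast\'erisque 331 (2010).
\bibitem[EG23]{EG23} M. Emerton, T. Gee, Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts, Ann. of Math. Studies 215 (2023).
\bibitem[EP20]{EP20} M. Emerton, V. Pa\v sk\=unas, On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras, J. \'Ec. polytech. Math. 7 (2020).
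\bibitem[HMS22]{HMS22} E. Hellmann, C. Margerin, B. Schraen, Density of automorphic points in deformation rings of polarized global Galois representations, Duke Math. J. 171 (2022).
\bibitem[HS16]{HS16} E. Hellmann, B. Schraen, Density of potentially crystalline representations of fixed weight, Compositio Math. 152 (2016).
\bibitem[He23]{He23} B. Hevesi, Ordinary parts and local-global compatibility at $\ell=p$, arXiv:2311.13514.
\bibitem[Ka50]{Ka50} I. Kaplansky, The Weierstrass theorem in fields with valuations, Proc. Amer. Math. Soc. 1 (1950).
\bibitem[Ki08]{Ki08} M. Kisin, Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).
\bibitem[Ki10]{Ki10} M. Kisin, Deformations of $G_{\Qp}$ and $\GL_2(\Qp)$ representations, Ast\'erisque 330 (2010).
\bibitem[Ma22]{Ma22} S. Mann, Faithfulness of generalised Verma modules for Iwasawa algebras, arXiv:2202.08170.
\bibitem[Na10]{Na10} K. Nakamura, Deformations of trianguline $B$-pairs and Zariski density of two dimensional crystalline representations, arXiv:1006.4891.
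\bibitem[Na14]{Na14} K. Nakamura, Zariski density of crystalline representations for any $p$-adic field, arXiv:1104.1760.
\bibitem[ST03]{ST03} P. Schneider, J. Teitelbaum, Algebras of $p$-adic distributions and admissible representations, Invent. Math. 153 (2003).
\bibitem[Ze80]{Ze80} A. Zelevinsky, Induced representations of reductive $p$-adic groups II, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).
\end{thebibliography}
\end{document}
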